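\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\kk}{\langle k\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{On the classification of invisibility cloaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

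\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove a converse to the blow-up construction of invisibility cloaks.
In dimensions $n\ge3$, consider a conductivity that is smooth on a connected
region next to the boundary and degenerates in an arbitrary way at the edge of that
region. If it has the Dirichlet-to-Neumann map of the homogeneous medium, then it is obtained from that
medium by blowing up a null set. For Maxwell's equations, a medium of this kind that is
invisible at two frequencies is the vacuum in other coordinates, and a
nonmagnetic cloak cannot be perfect even at one frequency.
\bigskip

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain with smooth connected
boundary, and let $\sigma=(\sigma^{jk}(x))$ be a conductivity, that is, a real symmetric
positive definite matrix function. A boundary voltage $f$ produces the
potential $u$ with
\[
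\p_j\sigma^{jk}\p_ku=0\ \hbox{ in }\Omega,\qquad u|_{\p\Omega}=f,
\]
where repeated indices are summed. The measurements in Calder\'on's problem
\cite{C} are the Dirichlet-to-Neumann map
$\Lambda_\sigma f=\nu_j\sigma^{jk}\p_ku|_{\p\Omega}$ or, equivalently, the energies
\begin{equation}\label{energy}
\int_{\p\Omega}f\,\Lambda_\sigma f\,dS=\min_{u|_{\p\Omega}=f}E(u),\qquad
E(u)=\int\sigma^{jk}\p_ju\,\p_ku\,dx .
\end{equation}
They do not change when $\sigma$ is replaced by
\[
F_*\sigma=\frac{dF\,\sigma\,dF^{t}}{|\det dF|}\circ F^{-1},
\]
where $F$ is a diffeomorphism fixing the boundary. The relation
$\sigma^{jk}=(\det g)^{1/2}g^{jk}$ identifies conductivities with Riemannian
metrics $g$, so the problem makes sense on a manifold. We write $1$ for the
homogeneous isotropic conductivity.

Greenleaf, Lassas and Uhlmann \cite{GLU} found that a singular change of
variables can hide an entire region. For the homogeneous background their
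result reads as follows.

\begin{theorem}\label{glu}
Let $D\subset\subset\Omega$ be a smooth subdomain, let $y\in D$, and let
$\Phi:\overline\Omega\setminus\{y\}\to\overline\Omega\setminus\overline D$ be a
diffeomorphism that fixes $\p\Omega$ and satisfies $d\Phi\ge c_0I$ and
$\det d\Phi(x)\ge c_1|x-y|^{-1}$ with $c_0,c_1>0$. Then $\Phi_*1$, continued into $D$ by any
smooth positive conductivity, has the Dirichlet-to-Neumann map $\Lambda_1$.
\end{theorem}

The same blow-up gives the electromagnetic cloak of Pendry, Schurig and Smith
\cite{PSS}, analyzed in \cite{GKLU}; see also \cite{Le}. The question we take
up is whether a perfect cloak can be built in any other way. We show that it
cannot, if the material is smooth away from its singular set. Nothing is
assumed about the size or shape of that set, about the behavior of the material
near it, or about the topology of the device. In physical terms, the infinite
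anisotropy of the known cloaks is unavoidable, and so is their magnetic response.

For nonsingular media, uniqueness was proved for smooth isotropic
conductivities in \cite{SU}, for real-analytic metrics in \cite{LeU,LU,LTU}, and
near Euclidean and conformally Euclidean metrics in \cite{Lin,MS}. The
following result was obtained recently in \cite{O1}.

\begin{theorem}\label{oai}
Let $g_1,g_2$ be smooth Riemannian metrics on a compact connected manifold with
boundary, of dimension $n\ge3$. If their Dirichlet-to-Neumann maps agree,
then $g_1=F^*g_2$ for a diffeomorphism $F$ fixing the boundary.
\end{theorem}

Compactness excludes cloaks, since the metric in Theorem \ref{glu} is
incomplete. Some smoothness is also needed for uniqueness, which fails for rough
scalar conductivities \cite{O2,CJLT}. Degenerate media have been studied
under integrability conditions, in the plane in \cite{ALP} and for scalar
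conductivities in \cite{CJLT}. For Maxwell's equations, the results of
\cite{OPS,KSU} at a fixed frequency and of \cite{KLS} in the time domain
concern nonsingular media whose permittivity is a scalar multiple of the permeability. Below, the two
tensors may be independent.

Our proof does not use Theorem \ref{oai}, but it owes its outline to
\cite{O1}. From that paper we take the idea of transferring solutions by a
mixed Green's function, shrinking the set that carries the transfer, and
closing a bootstrap by a comparison of degree raising and lowering operators.
The continuation of Green's functions goes back to \cite{LU,LTU}, and such
comparisons appear in tensor tomography \cite{PSU}. Three ingredients are new. Proposition
\ref{loc} localizes the transfer without any information on the rest of the
manifold. Proposition \ref{est} is an estimate for systems whose components
have different principal parts. Relation (\ref{compat}) isolates birefringence. We treat
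only the homogeneous background, which is the one relevant to invisibility.

\section{Classification}

Let $M$ be a connected smooth $n$-manifold whose boundary is identified with
$\p\Omega$, and let $\sigma$ be a smooth conductivity on $M$. We do not assume that
$M$ is compact or complete. The main example is
$M=\overline\Omega\setminus D$, where the compact set $D$ consists of the
singular set and of everything behind it.

Let $\cV_{\max}$ be the Hilbert space of functions $u\in H^1_{\rm loc}(M)$ with
$E(u)<\infty$, with squared norm $E(u)+\|u\|^2_{L^2(\p M)}$. Let $\cV_{\min}$ be the
closure of the smooth functions with compact support, which need not
vanish on $\p M$. These spaces describe an insulating and a grounded lining
of the cloak, respectively. Fix any closed space $\cV$ with
$\cV_{\min}\subset\cV\subset\cV_{\max}$, and define $\Lambda_\sigma$ by taking
the minimum in (\ref{energy}) over $\cV$.

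\begin{theorem}\label{main}
Let $n\ge3$. Then $\Lambda_\sigma=\Lambda_1$ if and only if there are a compact
set $Z\subset\Omega$ of measure zero and a diffeomorphism
$F:M\to\overline\Omega\setminus Z$ such that
\[
F|_{\p\Omega}=Id,\qquad F_*\sigma=1,\qquad \cV=\{u\circ F:\ u\in H^1(\Omega)\}.
\]
\end{theorem}

For $\cV=\cV_{\min}$ the last condition says that $Z$ has zero Newtonian
capacity. For $\cV=\cV_{\max}$ it says that $Z$ is removable for functions of
finite Dirichlet integral. The theorem determines how anisotropic a cloak has
to be.

\begin{corollary}\label{border}
Let $M=\overline\Omega\setminus D$ be connected, where $D\subset\Omega$ is compact and has
positive measure. Let $\cV$ be $\cV_{\min}$ or $\cV_{\max}$. If
$\Lambda_\sigma=\Lambda_1$, then the anisotropy
$\mathcal K=\|\sigma\|/(\det\sigma)^{1/n}$ does not belong to $L^{n/2}(M)$.
\end{corollary}

\noindent{\bf Example.} The cloak of \cite{GLU} is $\Phi_*1$, with
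$\Omega=B(0,2)$ and $\Phi(x)=(1+|x|/2)x/|x|$. Here $F=\Phi^{-1}$ and
$Z=\{0\}$. The function $\mathcal K(y)^{n/2}$ is comparable to $(|y|-1)^{-1}$, so
$\mathcal K\in L^q$ for every $q<n/2$. The exponent in Corollary \ref{border}
is therefore sharp.
\medskip

We deduce Theorem \ref{main} from a statement that involves no boundary
condition at the singular set and that also covers electromagnetic waves. Let $N$ be a
connected manifold without boundary containing
$\cO=\R^n\setminus\overline\Omega$ as an open subset. We consider on $N$ either
the operator $\cP=-\p_j\sigma^{jk}\p_k$ or, when $n=3$ and $N$ is oriented, the
Maxwell operator
\[
\cP(E,H)=(\curl H-\omega\eps E,\ \curl E-\omega\mu H),\qquad\omega>0 .
\]
Here $E$ and $H$ are one-forms, and $H$ is $i$ times the magnetic field. The
permittivity $\eps$ and the permeability $\mu$ are two smooth conductivities,
independent of $\omega$. On $\cO$ the medium is homogeneous: $\sigma=1$, or
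$\eps=\mu=1$.

A {\it Green operator} is a continuous linear map $G$ from smooth compactly
supported sources to smooth fields such that $\cP G=I$ and
$\int f'\cdot Gf=\int f\cdot Gf'$. Any well-posed reciprocal model of the device
provides one, whether or not the fields penetrate the singular set. Let $G_0$
be the decaying, respectively outgoing, Green operator of the homogeneous
medium in $\R^n$. We call the medium {\it invisible} (at the frequency
$\omega$) if it has a Green operator with
\[
Gf=G_0f\ \hbox{ in }\cO\qquad\hbox{for all }f\in C_0^\infty(\cO).
\]

\begin{theorem}\label{green}
Assume one of the following.
\begin{itemize}
\item[(a)] The conductivity $\sigma$ is invisible.
\item[(b)] The medium $(\eps,\mu)$ is invisible at two different frequencies.
\item[(c)] The medium $(\eps,\mu)$ is invisible at one frequency, and either the metric
of $\mu$ is flat or $\eps$ is a scalar function times $\mu$.
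\end{itemize}
Then there is a diffeomorphism $F$ of $N$ onto an open subset of $\R^n$, equal
to the identity on $\cO$, that takes the medium to the homogeneous one and $G$
to the restriction of $G_0$.
\end{theorem}

Conversely, if such an $F$ exists, pulling back $G_0$ shows that the medium is
invisible at every frequency. The conclusion implies $\eps=\mu$. Thus, by (c), a medium
with $\mu=1$ in a connected open set $N\subset\R^3$ can be invisible at some
frequency only if $\eps=1$ in all of $N$.
\medskip

\noindent{\bf Proof of Theorem \ref{main}, assuming Theorem \ref{green}.}
Sufficiency follows by changing variables in (\ref{energy}). Suppose that
$\Lambda_\sigma=\Lambda_1$. By elliptic regularity, $\Lambda_\sigma$ differs from
the Dirichlet-to-Neumann map of a compact collar of $\p M$, grounded on its
inner side, by an operator from $H^{1/2}$ to $C^\infty$. The collar map therefore has
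the same full symbol as $\Lambda_1$. This symbol determines the Taylor series of the
metric in boundary normal coordinates \cite{LeU}. Gluing along these coordinates,
we get a smooth manifold $N=M\cup\cO$ with a smooth conductivity.

Let $\cV_N$ consist of the functions whose restrictions lie in $\cV$ and in
$\dot H^1(\R^n)|_{\cO}$ and have the same trace on $\p\Omega$. With the energy
norm it is a Hilbert space, and
$C_0^\infty(N)\subset\cV_N\subset H^1_{\rm loc}(N)$. Let $Gf$ be the Riesz
representative of $u\mapsto\int fu$. This defines a Green operator. The function $Gf$
minimizes $\frac12E(u)-\int fu$. If $f$ is supported in $\cO$, minimizing first over the values in $M$ shows that
$Gf|_\cO$ depends only on $f$ and $\Lambda_\sigma$. So $\sigma$ is invisible.

Theorem \ref{green} now identifies $N$ with $\R^n\setminus Z$, where
$Z\subset\Omega$ is compact, and $G$ with $G_0$. Hence
\[
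\int_{\R^n\setminus Z}|\nabla G_0f|^2=\int fG_0f=\int_{\R^n}|\nabla G_0f|^2 .
\]
If $f$ is a positive radial bump in $\cO$, then $\nabla G_0f$ has no zeros in $\Omega$.
Thus $Z$ has measure zero. Finally, the functions $G_0f$ with
$f\in C_0^\infty(\R^n\setminus Z)$ have trivial orthogonal complement both in
$\cV_N$ and in $\dot H^1(\R^n)$, so these spaces coincide. $\square$
\medskip

\noindent{\bf Proof of Corollary \ref{border}.} For $\Phi=F^{-1}$ we have
$\mathcal K^{n/2}\circ\Phi=\|d\Phi\|^n/\det d\Phi$, and so
$\int_M\mathcal K^{n/2}=\int_{\Omega\setminus Z}\|d\Phi\|^n$. For either choice of
$\cV$, the set $Z$ is removable for functions of finite Dirichlet integral. If the integral were finite, we would
have $\Phi\in W^{1,n}(\Omega)$ and $\Phi|_{\p\Omega}=Id$. This gives
$|M|=\int_\Omega\det d\Phi=|\Omega|$, a contradiction. $\square$

\section{Localization}

We begin the proof of Theorem \ref{green}. In case (a) we put $\omega=0$. In case (b),
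every construction is made for both frequencies.

Solutions of $\cP u=0$ satisfy, in coordinates, a system
\[
\cL u=0,\qquad \cL=\Delta+\omega^2+\cR,
\]
whose principal part is diagonal, with entries $\sigma^{ij}\p_i\p_j$, or
$\eps^{ij}\p_i\p_j$ and $\mu^{ij}\p_i\p_j$. Write $h$ for $\sigma-1$ or
$(\eps-1,\mu-1)$. The coefficients of $\cR$ are polynomials in $\omega$ and the
2-jet of $h$, and they vanish when this jet does. In case (a) we take $\cL=-\cP$. For
Maxwell's equations, expand $\p_k\dv(\eps E)=0$, substitute
$\p_kE_j=\p_jE_k+\omega\epsilon_{kjl}(\mu H)^l$, and subtract
$\omega(\curl H-\omega\eps E)_k$; then do the same for $H$ (cf.\ \cite{EY}).

The scalar Carleman estimate applies to all components of $\cL$ with a common
weight. It gives unique continuation and propagation of smallness (see
\cite{LL}): if $\cA'$ is open and connected, $\cA\subset\cA'$ is compact and
$B'\subset\cA'$ is a ball, then solutions in $\cA'$ satisfy
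\begin{equation}\label{three}
\sup_{\cA}(|u|+|\nabla u|)\le C\big(\sup_{B'}|u|\big)^{\vartheta}
\big(\sup_{\cA'}|u|\big)^{1-\vartheta}
\end{equation}
for some $\vartheta\in(0,1)$. The kernel $G(y,y')$ is smooth off the diagonal, where it is
annihilated by the elliptic operator $\cL_y+\cL_{y'}$.

Let $\Gamma$ be the decaying or outgoing fundamental solution of
$-\Delta-\omega^2$. Then $\varpi G_0$ has the kernel $Q(\nabla_y)\Gamma(y-x)$,
where $\varpi=Q=1$ in case (a), while for Maxwell's equations
\[
\varpi=\omega,\qquad Q=\begin{pmatrix}\omega^2+\nabla\dv&\omega\curl\\
\omega\curl&\omega^2+\nabla\dv\end{pmatrix}.
\]
In the latter case $Qu=2\omega^2u$ for every vacuum field $u$.

Call $(U,F)$ a {\it flat pair} if $U\supset\cO$ is open and connected, and
$F:U\to\R^n$ is a local diffeomorphism that is the identity on $\cO$ and takes
the medium to the homogeneous one. Unique continuation, first in $y$ with
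$y'\in\cO$ and then in $y'$, shows that $G(y,y')$ is the pull-back of
$G_0(F(y),F(y'))$ whenever $F(y)\ne F(y')$. We use here that removing a fiber of
$F$ does not disconnect $U$. Since $G$ is smooth off the diagonal, $F$ is
injective. Moreover, the restriction of $G(y,\cdot)$ to any open part of $\cO$
determines $F(y)$, as the singular point of its analytic continuation. So any two
flat pairs agree where both are defined, and there is a largest one, $(U,F)$.
We have to prove that $U=N$.

Suppose not. Use the metric of $\sigma$, or of $\mu$. A point of $U$ close to
$\p U$ is the center of a geodesic ball in $U$, of radius $d$ less than the
injectivity radius, whose boundary contains a point $p\notin U$. On this ball
$F$ is a system of normal coordinates. After a rigid motion its image is
\[
B=\{x:\ |x+de_n|<d\},
\]
and $p$ has normal coordinates $0$. Choose $R$ with
$\overline\Omega\cup\overline B\subset\{|x|<R\}$, put $\cS=\{R<|x|<4R\}$, and take
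$\chi\in C_0^\infty(\{|x|<3R\})$ with $\chi=1$ for $|x|\le2R$. For a scalar solution
of $(\Delta+\omega^2)\phi=0$ in $\{|x|<3R\}$, set
\[
T\phi=\varpi\,G\big((-\Delta-\omega^2)(\chi\phi)\big).
\]
For Maxwell's equations the source is multiplied by the $6\times6$ identity
matrix, so that $T\phi$ has six columns. The source is supported in $\cS$.
Hence $\cP T\phi=0$ near $p$. Also, $T\phi=Q\phi$ on $B$.

We now fix coordinates $y$ in a neighborhood $V$ of $p$. In case (a) we take
the harmonic functions $y_j=Tx_j$. Since $T1=1$ near $p$ by unique continuation,
\begin{equation}\label{gaugea}
\p_jh^{jk}=0,\qquad T\phi=\phi\ \hbox{ for affine }\phi .
\end{equation}
For Maxwell's equations we take the semigeodesic coordinates of the metric $g$
of $\mu$, based on a small horizontal disc centered at $-de_3/2$. Then
\begin{equation}\label{gaugeb}
g_{3j}=\delta_{3j}.
\end{equation}
Both systems agree with the normal coordinates on $B$ near $p$. So they are indeed
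coordinates, and $h=0$ on $B$. In particular, $h$ vanishes to infinite order at
$0$. We identify $V$ with a ball centered at $0$.

It suffices to show that
\begin{equation}\label{goal}
h=0\ \hbox{ in a ball centered at }0 .
\end{equation}
Indeed, unique continuation then gives $G(y,x)=G_0(y,x)$ for $y$ in this ball and $x\in\cS$.
As above, the coordinates agree with $F$ wherever both are defined in this
ball. They extend $(U,F)$ across $p$, contrary to maximality.

Define $W\phi=T\phi-Q\phi$ in $V$. Then $W\phi=0$ on $B$ and
$\cL W\phi=-\cR Q\phi$. Our first aim is to show that $W$ is almost local near
$p$.

\begin{proposition}\label{loc}
Let $\delta,q>0$. For all sufficiently small $\ell$, and all entire solutions of
$(\Delta+\omega^2)\phi=0$,
\[
|W\phi(y)|+|\nabla W\phi(y)|\le\ell^q\sup_{|x-y|\le\delta\ell}|\phi(x)|,
\qquad|y|\le\ell .
\]
\end{proposition}

We need the classical radial Carleman estimate, with both signs of the
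exponent.

\begin{lemma}\label{radial}
Let $\rho_0$ be small, let $x_0\in B$ satisfy
$|x_0|\le\min(\rho_0,2\dist(x_0,\p B))$, and put $\rho=|y-x_0|$. There are
$\tau_0$ and $C$, independent of $x_0$, such that for real $\tau$ with $|\tau|\ge\tau_0$,
\[
\|\rho^{\tau+1/2}e^{|\tau|\rho}v\|_{L^2}\le
C\|\rho^{\tau+2}e^{|\tau|\rho}\cL v\|_{L^2},\qquad
v\in C_0^\infty(\{0<\rho<\rho_0\}).
\]
\end{lemma}

\noindent{\bf Proof.} Outside $B$ we have $|y|\le3\rho$. So the coefficients of
$\cR$ and their derivatives are $O(\rho^\infty)$, uniformly in $x_0$. Put
$t=\log\rho$, $\varphi=(\tau+1)t+|\tau|e^t$ and $u=e^\varphi\rho^{n/2-1}v$. On
$\R\times S^{n-1}$ let $P=e^\varphi\rho^{1+n/2}\cL\rho^{1-n/2}e^{-\varphi}$ and
$I=\int e^t(|\tau||\nabla u|^2+|\tau|^3|u|^2)$.

If $\cL=\Delta$, then $P=(\p_t-\varphi')^2+\Delta_{S^{n-1}}-(n-2)^2/4$, and
\[
\|Pu\|^2-\|P^*u\|^2=2\int4\varphi''|\p_tu|^2+(4\varphi''\varphi'^2-\varphi'''')|u|^2
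\ge c|\tau|^3\int e^t|u|^2 .
\]
The principal part of $\cR$ is real and diagonal, and its coefficients on the cylinder are $O(e^{2t})$ with their derivatives. It changes this commutator
by at most $C\rho_0I$. The lower order terms change $Pu$ by at most
$C(\rho_0I)^{1/2}$ in norm. Pairing $Pu$ with $|\tau|e^tu$ gives
$I\le C\|Pu\|^2+C|\tau|^3\int e^t|u|^2$. Together these yield $I\le C\|Pu\|^2$ when
$\rho_0$ is small. $\square$
\medskip

\noindent{\bf Proof of Proposition \ref{loc}.}
Let $\cX$ be the union of $B$, $\cS$ and a thin neighborhood of a path joining
them in $F(U)\setminus\{0\}$. Shrink $V$ so that it stays away from the last two
sets and from their preimages under $F$. For $x\in\cX$ and $y\in V\setminus\{x\}$ put
\[
K(x,y)=\varpi\,G(y,F^{-1}(x)),\qquad
\widetilde K(x,y)=K(x,y)-Q(\nabla_y)\Gamma(y-x),
\]
with the source variable written in the coordinates $F$. The entries of $\widetilde K$
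solve the Helmholtz equation in $x$ and vanish for $y\in B$. We have
\begin{equation}\label{rep}
W\phi(y)=\int\widetilde K(x,y)(-\Delta-\omega^2)(\chi\phi)(x)\,dx .
\end{equation}
For $3R<|x|<4R$, the solutions $K(x,\cdot)$ and $T\Gamma(x-\cdot)$ agree on
$B\cap V$, and hence on $V$. For such $x$,
\begin{equation}\label{rep2}
\widetilde K(x,\cdot)=W\Gamma(x-\cdot).
\end{equation}

Let $Y$ run through a real orthonormal basis of spherical harmonics, and let $k$
denote its degree. We use the expansion $\Gamma(x-x')=\sum_YS_Y(x)R_Y(x')$,
valid for $|x|>|x'|$, where
\[
R_Y(x)=j_k(|x|)|x|^kY(x/|x|),\qquad S_Y(x)=h_k(|x|)|x|^{2-n-k}Y(x/|x|).
\]
Here $j_k$ and $h_k$ are constants if $\omega=0$, and normalized Bessel and Hankel
functions otherwise \cite{CK}. Uniformly in $k$, they are bounded on bounded
intervals and $j_k\ge1/2$ near $0$. Thus a solution bounded by $1$ in a small
ball of radius $l$ is a sum of the $R_Y$ with coefficients $O(l^{-k})$.

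{\it Step 1.} Let $\cA=\{\rho_0/4\le|y|\le\rho_0/2\}$. We claim that for
$y\in\cA$, the functions $\widetilde K(\cdot,y)$ and
$\nabla_y\widetilde K(\cdot,y)$ extend from $B$, with uniform bounds, to a
fixed ball centered at $0$. Put $x_*=-2le_n$ and write
$K(x,y)=\sum c_Y(y)R_Y(x-x_*)$. In $\cA'=\{\rho_0/8<|y|<\rho_0\}$ we have
$\cL c_Y=0$ and $|c_Y|\le C_ll^{-k}$. In $\cA'\cap B$ we have
$c_Y=QS_Y(\cdot-x_*)$, so there $|c_Y|\le C^{k+1}$ with $C$ independent of $l$.
By (\ref{three}),
\[
|c_Y|+|\nabla c_Y|\le C_l\,(Cl^{\vartheta-1})^k\quad\hbox{on }\cA .
\]
For a sufficiently small fixed $l$ the series converges for $|x-x_*|\le4l$. This proves the claim.

{\it Step 2.} Let $x_0=-5\ell e_n$ and $x_{\pm i}=x_0\pm\ell e_i$, $1\le i<n$. Let
$x_j$ be one of these points and put $\rho=|y-x_j|$. Consider two kinds of functions
$w(y)$, with associated exponents $\kappa$:
\begin{itemize}
\item $w=WR_Y(\cdot-x_j)$, with $\kappa=k$;
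\item $w$ is the coefficient of $R_Y(x-x_j)$ in $\widetilde K(x,y)$, with
$\kappa=-k$.
\end{itemize}
Both vanish on $B$. The function $\cL w$ equals $-\cR QR_Y(\cdot-x_j)$ or
$-\cR QS_Y(\cdot-x_j)$. It is therefore supported in $\{\rho\ge\ell\}$ and bounded by
$C_q(k+1)^C\rho^{\kappa+q}$ for every $q$. On $\cA$ we have
$|w|+|\nabla w|\le C^{k+1}$, by (\ref{rep}) in the first case and by Step 1 in the second.

Let $\delta<1/2$, $q\ge1$ and $k_0=2(q+\tau_0)$. Cut $w$ off in $\cA$. For $k\ge k_0$, apply
Lemma \ref{radial} with $\tau=-\kappa-\delta k-q$, so that
$\tau_0\le|\tau|\le2k$. If $\ell$ is small, the maximum of
$\rho^{-\delta}e^{2\rho}$ on $[\ell,\rho_0]$ is attained at $\ell$ and exceeds any
given constant. Hence the right side in the lemma is at most
$C(k+1)^C\ell^{-\delta k}e^{2k\ell}$. Since $\rho\le9\ell$ for $|y|\le3\ell$,
\[
\|\rho^{-\kappa}w\|_{L^2(|y|\le3\ell)}\le C(k+1)^C\ell^{q-1/2}\,9^{\delta k}e^{2k\ell}.
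\]
For $k<k_0$ the same bound follows by taking $\tau=-k_0-q$. Now use interior
estimates on balls of radius $\ell/(k+1)$. As $q$ is arbitrary and $9<e^3$, we obtain
\begin{equation}\label{coef}
|w(y)|+|\nabla w(y)|\le C_{\delta,q}\,\ell^qe^{3\delta k}|y-x_j|^\kappa,\qquad|y|\le\ell .
\end{equation}

{\it Step 3.} Fix $y\notin B$ with $|y|\le\ell$. By (\ref{coef}), the series
$\sum S_Y(x-x_j)\,WR_Y(\cdot-x_j)(y)$ converges in
\[
E_j=\{x:\ |x-x_j|>e^{4\delta}|y-x_j|\},
\]
and the expansion of $\widetilde K(\cdot,y)$ at $x_0$ converges in
\[
B_0=\{x:\ |x-x_0|<e^{-4\delta}|y-x_0|\}.
\]
The sums are $O(\ell^{q-n})$ on bounded sets. By (\ref{rep2}), the first sum
equals $\widetilde K(\cdot,y)$ on the connected set $E_j\cap\cX$. The second
equals it on $B_0\cap B$. The sets $E_i\cap E_j$ are connected and contain
$\cS$. If $E_j\cap B_0$ is not empty, it is connected and contains a point of
the line through $x_0$ and $x_j$, and this point lies in $B$. So the series
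define a single-valued continuation of $\widetilde K(\cdot,y)$ to
$B\cup B_0\cup\bigcup_jE_j$.

Let $x$ lie neither in $B_0$ nor in any $E_j$. Subtracting the squares of the
defining inequalities, we find
\[
|(x-y)\cdot e_i|\le C\delta\ell\ \ (i<n),\qquad
|(x\cdot e_n+5\ell)^2-(y\cdot e_n+5\ell)^2|\le C\delta\ell^2 .
\]
So $x$ is within $C\delta\ell$ either of $y$ or of the mirror image of $y$ in
the plane $\{x\cdot e_n=-5\ell\}$. In the second case $x\in B$, if $\delta$ and $\ell$ are small. Thus
$\widetilde K(\cdot,y)$ continues to $\{|x-y|>C\delta\ell\}$, and it is
$O(\ell^{q-n})$ for $C\delta\ell<|x-y|<4C\delta\ell$. By Green's formula we may
replace $\chi$ in (\ref{rep}) by a cutoff whose gradient is supported in this
shell. The same argument applies to $\nabla_y\widetilde K$. Since $\delta$ and
$q$ are arbitrary, the proposition follows. $\square$

\section{A weighted estimate}

We shall record $W$ by its multipole moments, and we first describe the space
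in which they lie. Let $\cH_k$ be the space of harmonic polynomials in
$\zeta\in\C^n$ that are homogeneous of degree $k$. Put $d_k=\dim\cH_k$,
$\cH_{-1}=0$ and $\kk=k+1$. For a frame
$\theta=(\theta_1,\dots,\theta_n)\in SO(n)$ write $\eta=\theta_1+i\theta_2$.
Evaluation at $\eta$ embeds $\cH_k$ in $L^2(SO(n))$. We use the resulting norm, and we let
$\cH$ be the Hilbert sum of the $\cH_k$. For $u\in\cH_k$,
\[
\zeta_ju=X_j^+u+(\zeta\cdot\zeta)X_j^-u,\qquad X_j^+u\in\cH_{k+1},\qquad
X_j^-u=\frac{\p_{\zeta_j}u}{2k+n-2}.
\]
In $L^2(SO(n))$, the operator $X_j^+$ is multiplication by $\eta_j$.

\begin{lemma}\label{alg}
The operators $X_j^\pm$ are bounded on $\cH$. For $u\in\cH_k$ and
$\mathbf u\in\cH_k^n$,
\begin{gather}
|u(\zeta)|\le(C|\zeta|)^k\|u\|,\qquad
\dist(\bar\eta_ju,\cH_{k-1})\le C\kk^{-1/2}\|u\|,\label{alg1}\\
\|\theta_j\cdot\mathbf u\|^2\le\kk\dist(\bar\eta\cdot\mathbf u,\cH_{k-1})^2
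\qquad(j\ge3).\label{alg2}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} We have $\sum(X_j^+)^*X_j^+=2$. Since $\cH_k$ is
irreducible under $SO(n)$, taking traces gives
$\sum X_j^+(X_j^+)^*=2d_{k-1}/d_k$ on $\cH_k$. Therefore
\[
\sum_j\dist(\bar\eta_ju,\cH_{k-1})^2=2(1-d_{k-1}/d_k)\|u\|^2\le C\kk^{-1}\|u\|^2 .
\]
By irreducibility, our norm on $\cH_k$ is a multiple of the Fischer norm, for
which $\p_{\zeta_j}$ is the adjoint of $\zeta_j$. So $(X_j^+)^*=c_k\p_{\zeta_j}$
on $\cH_k$, and Euler's identity gives $kc_k=2d_{k-1}/d_k$. Hence
$\|\p_{\zeta_j}u\|\le Ck\|u\|$. This bounds $X_j^-$ and, by Taylor's formula,
$u(\zeta)$.

For (\ref{alg2}), let $SO(3)$ act on frames by rotating
$(\theta_1,\theta_2,\theta_j)$. Its raising operator $J$ is a derivation with
$J\eta=0$, $J\bar\eta=2\theta_j$ and $J\theta_j=-\eta$. For $v\in\cH_{k-1}$, the
function $f=\bar\eta\cdot\mathbf u-v$ has weight $k-1$ and satisfies
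$Jf=2\theta_j\cdot\mathbf u$ and $J^3f=0$. So $f$ involves only spins $l\le k+1$.
On these components $J^*J=l(l+1)-k(k-1)\le4k+2$. $\square$
\medskip

Put $X_j=X_j^+-\omega^2X_j^-$. This is multiplication by $\zeta_j$ modulo
$\zeta\cdot\zeta+\omega^2$. So the $X_j$ commute, and $\sum X_j^2=-\omega^2$.

Next we choose the weights. In the unit ball let
\[
s(y)=y_n+|y|^2/4,\qquad\Sigma_t=\{|y|<1,\ s(y)<t\},\qquad\Sigma=\Sigma_{1/10},
\]
and note that $|\nabla s|\ge1/2$. With $m_0=100n$, $s_0=1/40$ and a large constant
$A=A(n)$, define
\[
\psi(s)=\psi_m(s)=e^{m_0(2-s)}+A\int_{m_0}^me^{-\tau(s-s_0)}\frac{d\tau}\tau,
\qquad m\ge m_0,\quad|s|\le5/4 .
\]
As $m\to\infty$, these functions stay bounded for $s\ge1/20$ and tend to infinity
for $s\le s_0$. Uniformly in $m$,
\begin{equation}\label{psi}
\psi'\le-1,\qquad m_0|\psi'|\le\psi''\le\tfrac12\psi'^2,\qquad
|\psi^{(j)}|\le Ce^{\psi/200}\quad(1\le j\le4).
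\end{equation}
The first two inequalities are immediate. Write $\psi=\psi_I+\psi_{II}$ for the two
terms. Expressing $\psi_{II}'^2$ as a double integral gives
$\psi_{II}''\le m_0|\psi_{II}'|+A^{-1}e^{2m_0}\psi_{II}'^2$. Since
$2\psi_I''\le\psi_I'^2$ and $m_0\le|\psi_I'|$, the third inequality follows. For the last, let
$m_*=m$ if $s\le s_0$, and $m_*=\min(m,(s-s_0)^{-1})$ otherwise. Then
$|\psi^{(j)}|\le C(1+m_*)^j\psi$ and $\psi\ge(A/e)\log(m_*/m_0)$, which suffices for
large $A$.

We regard $\psi$ also as a function of $y$, and set
\[
r=r_m=r_0e^{-\psi_m}.
\]
The constant $r_0$ is taken so small that the $y$-derivatives of $\psi$ of orders $1$ to $4$ are
bounded by $r^{-1/100}$. For a sequence $f=(f_k)$ of functions with values in
$\cH_k$, or a vector of such sequences, put
\[
\cE(f)=\sum_k\int\big(r^{5/2}\kk|\nabla f_k|^2+r^2\kk^3|f_k|^2\big)\,dy .
\]

\begin{proposition}\label{est}
There are $r_0$ and $C$, independent of $m$, with the following property. Let
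$0\le\omega\le1$, and let $\cL=\Delta+\omega^2+\cR$ have a real diagonal principal
part. Assume that the coefficients of $\cR$ and their derivatives up to order
four are bounded by $2r^4$ in $\Sigma$. Let $\beta_0=0$,
$\frac14\le\beta_{k+1}-\beta_k\le1$, and let $w$ act on $\cH_k$ as
$w_k=\beta_1\cdots\beta_k\,r^{-k-2}$. Then
\begin{equation}\label{carl}
\cE(wu)\le C\|r^2w\,\cL(y,\nabla+X)u\|^2
\end{equation}
for all finite sequences $u$ of functions in $C_0^\infty(\Sigma)$.
\end{proposition}

\noindent{\bf Proof.} Put $f=wu$. Conjugation by $w$ takes $\p_j$ and $X_j^+$ to
the commuting operators $A_j$ and $S_j/r$, where
\[
(A_jf)_k=\p_jf_k-(k+2)(\p_j\psi)f_k,\qquad(S_jf)_k=\beta_k\eta_jf_{k-1}.
\]
It takes $X_j^-$ to an operator of size $O(r)$. Since
$(\nabla+X)^2+\omega^2=\Delta+2X\cdot\nabla$, the terms containing $X^-$ and
the lower order terms of $\cR$ contribute at most $Cr_0\cE(f)^{1/2}$ to the norm
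on the right of (\ref{carl}). We discard them and treat each component
separately. If its principal coefficients are $\delta^{ij}+h^{ij}$, what remains is
$P=P_0+P_1$, where
\[
P_0=2rS_jA_j,\qquad
P_1=r^2(\delta^{ij}+h^{ij})A_iA_j+h^{ij}(2rS_iA_j+S_iS_j).
\]
These formulas make sense for sequences with values in all of $L^2(SO(n))$, and
we take adjoints in this larger space. Let $\Pi$ act in the $k$-th place
as the projection onto the orthogonal complement of $\cH_k$.

{\it Step 1: removal of $P_1$.} The operators $P_0$, $P_1$ and their adjoints are sums of terms $c(y)\p^\alpha B$,
where $B$ is a product of at most $2-|\alpha|$ factors $\kk$, $S_j$, $S_j^*$. The
commutator of two such factors is $O(\kk)$, because $\beta_{k+1}-\beta_k$ is
bounded. The terms with $|\alpha|=2$ can be collected into
$\p_i\,r^2(\delta^{ij}+h^{ij})\p_j$, which is symmetric and so commutes with its
adjoint. It follows that $[P^*,P]-[P_0^*,P_0]$ is a sum of terms
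$c\,\p^\alpha B$ in which $|\alpha|\le2$, and $B$ shifts $k$ by a bounded amount and is
$O(\kk^{3-|\alpha|})$. Each $c$ is a product of two coefficients or their derivatives,
and at least one of the two comes from $P_1$ or $P_1^*$. Hence $|c|\le Cr^{2.9}$, and $|\nabla c|\le Cr^{2.9}$ when
$|\alpha|=2$. After one integration by parts, the quadratic form of this difference is
bounded by $Cr_0^{1/3}\cE(f)$.

The terms of $P_1^*$ without a factor $S_j^*$ preserve the spaces $\cH_k$. The
others contain $h$ or its derivatives, and (\ref{alg1}) gains a factor $\kk^{-1/2}$ when $\Pi$ is
applied to them. So $\|\Pi P_1^*f\|^2\le Cr_0\cE(f)$. Since
$\|Pf\|^2\ge\langle[P^*,P]f,f\rangle+\|\Pi P^*f\|^2$, we conclude that
\begin{equation}\label{reduce}
\|Pf\|^2\ge I-Cr_0^{1/3}\cE(f),\qquad
I=\|P_0f\|^2-\|P_0^*f\|^2+\tfrac12\|\Pi P_0^*f\|^2 .
\end{equation}

{\it Step 2: positivity of $I$.} Put $g_k=rf_k$, $\p_\eta=\eta\cdot\nabla$, and
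\[
g_k^+=(\p_\eta-\kk\p_\eta\psi)g_k,\qquad
g_k^-=(\p_{\bar\eta}+\kk\p_{\bar\eta}\psi)g_k .
\]
Then $(P_0f)_{k+1}=2\beta_{k+1}g_k^+$ and $(P_0^*f)_{k-1}=-2\beta_kg_k^-$. For every
frame and every real $b$, integration by parts gives
\begin{equation}\label{dbar}
\|(\p_\eta-b\p_\eta\psi)g\|^2-\|(\p_{\bar\eta}+b\p_{\bar\eta}\psi)g\|^2
=2b\int(\psi''|\p_\eta s|^2+\psi')|g|^2 .
\end{equation}
Let $\delta_k$ be the $L^2$ distance from $g_k^-$ to the functions with values in
$\cH_{k-1}$. Then, with integrals taken over $y$ and $\theta$,
\begin{gather*}
\tfrac14I=\sum_k\big((\beta_{k+1}^2-\beta_k^2)\|g_k^+\|^2+\beta_k^2J_k\big),\\
J_k=\tfrac12\delta_k^2+2\kk\int(\psi''|\p_\eta s|^2+\psi')|g_k|^2 .
\end{gather*}
The last integrand is negative for planes tangent to the level sets of $s$,
and $\delta_k$ compensates for this. Let $\nabla_\perp$ be the gradient in
the directions $\theta_3,\dots,\theta_n$. Apply (\ref{alg2}) to
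$\mathbf u=(\nabla+\kk\nabla\psi)g_k$, integrate by parts, and use $\psi'<0$. This gives
\[
n\kk\delta_k^2\ge\|\nabla_\perp g_k\|^2
+\int(\kk^2\psi'^2-\kk\psi'')|\nabla_\perp s|^2|g_k|^2 .
\]
By (\ref{psi}), the expression in parentheses is at least $\kk^2\psi''$. Since
$|\p_\eta s|^2+|\nabla_\perp s|^2\ge1/4$,
\[
J_k\ge\frac{\|\nabla_\perp g_k\|^2}{2n\kk}
+\kk\int\Big(\frac{\psi''}{8n}-2|\psi'|\Big)|g_k|^2
\ge\frac{\|\nabla_\perp g_k\|^2}{2n\kk}+\kk\|g_k\|^2 .
\]
We also have $\beta_{k+1}^2-\beta_k^2\ge\kk/16$, $\beta_k\ge k/4$ and, by
(\ref{dbar}), $\|g_0^+\|^2\ge J_0$. Therefore
\[
I\ge c\sum_k\big(\kk\|g_k^+\|^2+\kk\|\nabla_\perp g_k\|^2+\kk^3\|g_k\|^2\big).
\]
The gradient of $r^{1/4}g_k$ in the directions $\theta_1,\theta_2$ has norm
\[
\|\p_\eta(r^{1/4}g_k)\|\le\|g_k^+\|+C\kk\|g_k\| .
\]
Since $r^{1/4}g_k=r^{5/4}f_k$, it follows that $I\ge c\,\cE(f)$, with $c$ independent of
$r_0$ and $m$. Now (\ref{reduce}) proves the proposition when $r_0$ is small.
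$\square$

\section{Continuation}

We now prove (\ref{goal}), and with it Theorem \ref{green}.

Dilate so that the ball $\{|y|<\ell\}$ becomes the unit ball, and keep the
notation. The frequency becomes $\ell$ times the original one, and $B$ gets the
radius $d/\ell$. We multiply $T$ and $W$ by $\ell^{\deg Q}$, so that $Q$ keeps
its form. For small $\ell$ we have $s\ge|y|^2/5$ outside $B$. Thus
$\Sigma\setminus B$ stays away from the unit sphere. Fix a smooth function $\chi_0(s)$
equal to $1$ for $s\le1/20$ and to $0$ for $s\ge1/12$. In what follows, constants are
independent of $\ell$ and $m$ unless stated otherwise.

The function $\Phi(x)=e^{x\cdot X}1$ is an $\cH$-valued solution of the Helmholtz
equation. Since $X_j$ changes the degree by one,
$\|\Phi_k(x)\|\le e^{C|x|}(C|x|)^k/k!$. Define the moments of $W$ by
\[
a(y)=e^{-y\cdot X}\,W\Phi(y),\qquad\hbox{so that}\qquad
a_k(y)=W[\Phi_k(\cdot-y)](y).
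\]
They vanish on $B$ and satisfy
\begin{equation}\label{aeq}
\cL(y,\nabla+X)a=-\cR(y,X)Q(X)1 .
\end{equation}
The right side has components of degree at most four. By Proposition \ref{loc},
for any $\delta>0$ and all small $\ell$,
\begin{equation}\label{init}
\|a_k(y)\|+\|\nabla a_k(y)\|\le\delta^k/k!,\qquad|y|\le1 .
\end{equation}
We fix $\delta$ so that $2\delta\le r_{m_0}$ in the unit ball, and
$2\delta\le r_m$ on $\{s\ge1/20\}$ for every $m$.

Consider the following two assertions.
\begin{itemize}
\item[$(A_m)$] The coefficients of $\cR$ and their derivatives up to order four are
bounded by $r_m^4$ in $\Sigma$.
\item[$(B_m)$] $\sum_k\|k!\,r_m^{-k}a_k\|^2_{H^1(\Sigma)}<\infty$.
\end{itemize}
Both hold for $m=m_0$ if $\ell$ is small. We show that, for one sufficiently small $\ell$,
they imply $(A_{m'})$ and $(B_{m'})$ whenever $m'\ge m$ and
$r_m\le2^{1/4}r_{m'}$. Since $\psi_m$ depends continuously on $m$, they then hold
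for all $m$. Letting $m\to\infty$ in $(A_m)$ gives $h=0$ in $\Sigma_{s_0}$, which is
(\ref{goal}).

So assume $(A_m)$ and $(B_m)$, and write $r=r_{m'}$.
\medskip

{\it Step 1: bounds for the moments.} The hypothesis on $\cR$ in Proposition
\ref{est} holds. For an integer $k_1$, take
$\beta_k=(k+3\min(k,k_1))/4$. Then
$\beta_1\cdots\beta_k\le C(k_1)3^{-k}k!$. By $(B_m)$, the norms
$\|w_ka_k\|_{H^1(\Sigma)}$ decay geometrically in $k$. Equation (\ref{aeq})
expresses the principal part of $\cL$ applied to $a_k$ in terms of $a_j$ and
$\nabla a_j$ with $|j-k|\le2$. By ellipticity, $\|w_k\chi_0a_k\|_{H^2}$ also decays
geometrically. The constants here may depend on $m$ and $k_1$. We use the decay only to
justify (\ref{carl}) for $u=\chi_0a$, by truncation in $k$.

The right side of (\ref{carl}) is bounded uniformly. For the source term in
(\ref{aeq}), this is because $r^2w_k\le Cr^{-4}$ for $k\le4$. For the commutator with
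$\chi_0$, it follows from (\ref{init}) and $w_k\le k!(2\delta)^{-k-2}$ on
$\{s\ge1/20\}$. Let $k_1\to\infty$ and use Fatou's lemma, together with
(\ref{init}) on $\{s\ge1/20\}$. We obtain $(B_{m'})$ and, since $r$ increases
with $s$,
\begin{equation}\label{moments}
\|a_k\|_{L^2(\Sigma_t)}\le C\,r(t)^{k+1}/k!,\qquad0\le t\le1/10 .
\end{equation}

{\it Step 2: negligible functions.} Call a family of smooth functions in the unit ball
{\it flat} if its members vanish on $B$ and all their derivatives are
$O(\ell^\infty)$. The dilations of a fixed smooth function vanishing on $B$ form a
flat family, and they still do after multiplication by a power of $\ell$. Let $\cN_b$ consist
of the flat families such that
\[
\|u\|_{C^j(\Sigma_t)}\le C_{j,q,b'}\,\ell^q\,r(t)^{b'}
\qquad\hbox{for all }j,\ q,\ b'<b,\ 0\le t\le1/10,
\]
uniformly over the triples $(\ell,m,m')$ under consideration. These classes are closed under
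differentiation and division by $\ell$, and $\cN_b\,\cN_c\subset\cN_{b+c}$.

For a flat family to lie in $\cN_b$, it is enough that
$\|u\|_{L^2(\Sigma_t)}\le C_{b'}\ell^{-C}r(t)^{b'}$ for all $b'<b$. Indeed, $u$
extends smoothly by zero to the set $\{s<t\}$, which is a ball of radius
$2\sqrt{1+t}$. On this ball we interpolate between $L^2$ and $C^J$ with $J$ large. In
particular, $h\in\cN_4$.

We write $\equiv$ for equality modulo $\cN_5$. It remains to prove that
\begin{equation}\label{last}
h\equiv0 .
\end{equation}
This bounds the quantities in $(A_{m'})$ by $C\ell r^4$, and so gives
$(A_{m'})$ once $\ell$ is small.

Call a frame {\it admissible} if $|\eta\cdot e_n|>3/4$. Then
$|\p_\eta s|\ge1/4$, and so $\psi''|\p_\eta s|^2+\psi'\ge1$. Applying (\ref{dbar})
to $g=r^{-b}\chi_0u$, with $0<b<5$, we find that for admissible frames and flat $u$,
\begin{equation}\label{integ}
\p_\eta u\equiv0\quad\hbox{implies}\quad u\equiv0 .
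\end{equation}
Admissible frames form an open set, so the corresponding matrices $\eta\otimes\eta$ span the
symmetric trace-free matrices.
\medskip

{\it Step 3: exponential solutions.} Fix an admissible frame, let $\kappa=\pm\omega$,
and put $\p_\theta=\theta_3\cdot\nabla$ and
\[
\zeta=\lambda\eta+i\kappa\theta_3,\qquad\lambda\in\C .
\]
Since $\zeta\cdot\zeta=-\omega^2$, we have $\sum_k\Phi_k(x)(\zeta)=e^{\zeta\cdot x}$.
By (\ref{alg1}) and (\ref{moments}),
\[
\|e^{-\zeta\cdot y}\,We^{\zeta\cdot x}\|_{L^2(\Sigma_t)}\le C\,r(t)\,e^{Cr(t)|\zeta|}.
\]
In case (a) let $u_0=1$. For Maxwell's equations let $u_0=(\eta,\pm\eta)$, with the
sign of $\kappa$. Then $e^{\zeta\cdot y}u_0$ is a vacuum field, because
$\eta\times\theta_3=i\eta$. The function $Te^{\zeta\cdot x}$, respectively
$(2\omega^2)^{-1}(Te^{\zeta\cdot x})u_0$, is a solution of $\cP u=0$ of the form
\[
u=e^{\zeta\cdot y}\Big(u_0+\sum_{j\ge0}\lambda^jb_j(y)\Big).
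\]
Each $b_j$ is a power of $\ell$ times the dilation of a fixed function vanishing on $B$, so it is flat.
Cauchy's estimate on $|\lambda|=1/r(t)$ gives
$b_j\in\cN_{j+1}$. Thus $b_j\equiv0$ for $j\ge4$, and all products of $h$ with the
$b_j$ are negligible. The coefficient of $\lambda^j$ in $e^{-\zeta\cdot y}\cL u=0$ reads
\[
(\Delta+2i\kappa\p_\theta)b_j+2\p_\eta b_{j-1}\equiv0,\qquad j\ge3 .
\]
By (\ref{integ}), $b_3\equiv0$, and then $b_2\equiv0$.

In case (a) we have $b_0=b_1=0$ by (\ref{gaugea}). The coefficient of $\lambda^2$
then gives $h(\eta,\eta)\equiv0$. Hence $h\equiv cI$ for a flat scalar $c$.
Since $h$ is divergence free, $\nabla c\equiv0$, and $c\equiv0$ by
(\ref{integ}). This proves (\ref{last}) for conductivities.
\medskip

{\it Step 4: Maxwell's equations.} Multiply $H$ by the sign of $\kappa$. The
equations become $\curl E=\kappa\mu H$ and $\curl H=\kappa\eps E$, with
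$E=e^{\zeta\cdot y}(\eta+b^E)$ and $H=e^{\zeta\cdot y}(\eta+b^H)$. Put
\[
b^\pm=\tfrac12(b^E\pm b^H),\qquad\gamma^+=\tfrac12(\mu+\eps)-1,\qquad
\gamma^-=\tfrac12(\mu-\eps).
\]
Each of the triples $(b,\gamma,\nu)=(b^+,\gamma^+,0)$ and $(b^-,\gamma^-,2\kappa)$
satisfies
\[
(\nabla+\zeta)\times b-(\kappa-\nu)b\equiv\kappa\,\gamma\eta,\qquad
b\equiv b_0+\lambda b_1,
\]
coefficientwise in $\lambda$. The coefficients of $\lambda^2$ and $\lambda$ give
\[
b_1\equiv u\eta,\qquad b_0\equiv\nabla u+i\nu u\theta_3+\kappa v\eta
\]
for some scalar functions $u$ and $v$. Insert this in the constant term. After absorbing the
sign $(\kappa-\nu)/\kappa$ into $u$, we find
\[
\gamma\eta\equiv i\theta_3\times\nabla u-\nabla u-i\nu u\theta_3+\nabla v\times\eta+\nu v\eta .
\]
With $D=\p_\theta+i\nu$, the three components of this relation are
\[
\gamma(\eta,\eta)\equiv-2\p_\eta u,\qquad
\gamma(\eta,\theta_3)\equiv i\p_\eta v-Du,\qquad
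\gamma(\eta,\bar\eta)\equiv-2iDv .
\]
Eliminating $u$ and $v$, we arrive at
\begin{equation}\label{compat}
\p_\eta^2\,\gamma(\eta,\bar\eta)+2\p_\eta(\p_\theta+i\nu)\,\gamma(\eta,\theta_3)
-(\p_\theta+i\nu)^2\,\gamma(\eta,\eta)\equiv0 .
\end{equation}
This holds for $\gamma^+$ with $\nu=0$, and for $\gamma^-$ with $\nu=\pm2\omega$.

We first show that $\gamma^-\equiv0$. The left side of (\ref{compat}) is a quadratic
polynomial in $\nu$ with leading coefficient $\gamma(\eta,\eta)$. In case (b), the polynomial for $\gamma^-$ is
negligible at four values of $\nu$. If the metric of $\mu$ is flat, then
$\mu=1$ in our coordinates. So $\gamma^+=-\gamma^-$, and we have the three values
$0,\pm2\omega$. In both situations the distances between the values are comparable to
$\ell$. Hence $\gamma^-(\eta,\eta)\equiv0$, and $\gamma^-\equiv cI$ for a flat scalar $c$. If
$\eps=(1-2c)\mu$ with $c$ scalar, then $c\in\cN_4$, and again
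$\gamma^-=c\mu\equiv cI$. In all cases (\ref{compat}) now reads
$\p_\eta^2c\equiv0$. By (\ref{integ}), $c\equiv0$.

It follows that $\gamma^+\equiv\mu-1$. Write the metric of $\mu$ as $I+k$. Then
$k\in\cN_4$ and $\mu-1\equiv\frac12(\tr k)I-k$. Relation (\ref{compat}) with $\nu=0$
becomes
\[
\p_\eta^2k(\theta_3,\theta_3)-2\p_\eta\p_\theta k(\eta,\theta_3)+\p_\theta^2k(\eta,\eta)\equiv0 .
\]
The left side equals $\mathsf R(\eta\times\theta_3,\eta\times\theta_3)=-\mathsf R(\eta,\eta)$,
where
\[
\mathsf R^{ab}=\epsilon^{aij}\epsilon^{bpq}\p_i\p_pk_{jq}
\]
is a multiple of the linearized Einstein tensor. So $\mathsf R\equiv cI$. Since $\mathsf R$ is divergence
free, $\mathsf R\equiv0$, as in Step 3. By (\ref{gaugeb}) we have $k_{3j}=0$, and therefore
\[
\mathsf R^{11}=\p_3^2k_{22},\qquad\mathsf R^{22}=\p_3^2k_{11},\qquad
\mathsf R^{12}=-\p_3^2k_{12}.
\]
Every point of $\Sigma_t\setminus B$ is joined to $B$ by a vertical segment in
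$\Sigma_t$. Integrating twice along these segments gives $k\equiv0$. Hence
$\mu-1\equiv0$ and $\eps-1\equiv0$, which is (\ref{last}). This proves Theorem
\ref{green}. $\square$
\medskip

We remark that Step 4 is the only place where the second frequency in (b), or the
additional condition in (c), is used. For every function $f$, the tensor
$\gamma=(\omega^2f+\frac14\Delta f)I-\frac12\nabla^2f$ satisfies (\ref{compat})
with $\nu=\pm2\omega$. So the argument does not classify the general media that are
invisible at a single frequency.

\end{document}
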